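# Addition theorems with many terms and the Buchstaber–Krichever conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the equation $\sum_{i=1}^N a_i(x)b_i(y)c_i(z)=0$ on $x+y+z=0$, with all $3N$ functions unknown. Every local analytic solution comes from a commutative algebraic group. On an abelian variety of dimension $g$, a nondegenerate solution has at least $g+2$ terms. Under an ampleness condition, automatic for simple abelian varieties, the solutions with $g+2$ terms are exactly the Baker–Akhiezer addition formulas of curves. As a consequence we prove the Buchstaber–Krichever conjecture on the Schottky problem without the general position hypotheses of earlier work.

## 1. Introduction

We work over $\mathbb C$ and consider

$$\sum_{i=1}^N a_i(x)\,b_i(y)\,c_i(z)=0\qquad (x+y+z=0).\tag{1}$$

### Known results

Braden and Buchstaber [BB], building on [BC], solved the three-term equation and a determinantal four-term equation in one variable. The solutions are elliptic. They also wrote down longer equations of the form (1), which they left unsolved. Buchstaber and Krichever [BK1] solved the one-variable case $a_i=b_i$, $N=4$, where curves of genus two appear.

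Curves give solutions in every genus. Let $C\subset JC$ be an Abel–Jacobi curve of genus $g$, and let $p_1,\dots,p_{g+2}\in C$ be distinct. For a suitable vector $e$ and constants $\kappa_i\ne0$,

$$\sum_{i=1}^{g+2}\kappa_i\,\theta(x+e+p_i)\,\theta(y+p_i)\,\theta(z+p_i)=0\qquad(x+y+z=0).\tag{2}$$

This is the Baker–Akhiezer addition formula of [BK2]. By [Gr] it is equivalent to Gunning's multisecant formula. Buchstaber and Krichever conjectured that an addition formula of this length characterizes Jacobians.

To state this geometrically, let $(A,\Theta)$ be an indecomposable principally polarized abelian variety, with $\Theta$ symmetric. Let $K$ be the vector of second order theta functions. Call a finite set $\Gamma\subset A$ **dependent** if the vectors $K(p+w)$, $p\in\Gamma$, are linearly dependent for every $w$. The conjecture says that a dependent set of $g+2$ points forces $A$ to be a Jacobian. To my knowledge, the best results are the following, and both assume general position.

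- Grushevsky [Gr] assumes that for some $k\ne l$ the vectors $K(p_i-\frac{p_k+p_l}2)$ have rank exactly $g+1$.
- Pareschi and Popa [PP] assume that $\Gamma$ is *theta-general*: any $g$ of its points lie on a translate of $\Theta$ missing any prescribed further point of $\Gamma$. Their lower bound $|\Gamma|\ge g+2$ uses the same assumption. Gulbrandsen and Lahoz [GL] extend their theorem to finite schemes.

Theta-generality does not follow from dependence. It fails, for example, for $g+2$ points of a hyperelliptic curve that include a conjugate pair.

### New results

**Theorem A.** *Let $(A,\Theta)$ be an indecomposable principally polarized abelian variety of dimension $g\geq1$, and let $\Gamma$ be a dependent set of at most $g+2$ points. Assume that no dependent subset of $\Gamma$ lies in a translate of a proper abelian subvariety. Then $|\Gamma|=g+2$, $(A,\Theta)$ is the Jacobian of a smooth curve, and $\Gamma$ lies on an Abel–Jacobi curve.*

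For simple $A$ the assumption is empty. In general it cannot be omitted. If $A$ contains an elliptic curve $E$ with $\Theta\cdot E=2$, then any five points of $E$ are dependent. The indecomposable $(A,\Theta)$ of this kind depend on $g(g-1)/2+1$ moduli, which exceeds $3g-3$ for $g\ge6$.

Theorem A follows from a result in which neither a polarization nor the form of the functions is given. Let $A=V/\Lambda$ be an abelian variety. A nonzero meromorphic function $f$ on $V$ is *multiplicative* if $f(x+\lambda)=\chi(\lambda)f(x)$ for a character $\chi$ of $\Lambda$, its multiplier. Its divisor is then a divisor on $A$. A **solution on $A$** is a solution of (1) in nonzero meromorphic functions on $V$ such that all $a_i/a_j$, $b_i/b_j$ and $c_i/c_j$ are multiplicative.

Solutions are **equivalent** if they are related by the following operations, which generalize symmetries used in [BB]:

- multiplying all $a_i$, or all $b_i$, or all $c_i$, by a common function;
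- multiplying $a_i,b_i,c_i$ by $\kappa e^{\ell(x)},\kappa'e^{\ell(y)},\kappa''e^{\ell(z)}$ for one $i$, where $\ell$ is linear and $\kappa\kappa'\kappa''=1$;
- translating $x,y,z$ by vectors with sum zero.

A solution is **degenerate** if there are $v\in V$ and $\nu_1,\dots,\nu_N\in\mathbb C$, with $v\neq0$ or the $\nu_i$ not all equal, such that

$$\sum_i e^{\nu_i\epsilon}a_i(x)b_i(y)c_i(z)=0\quad\text{whenever }x+y+z=\epsilon v,\ \epsilon\in\mathbb C.$$

For $v=0$ this says that a proper subsum vanishes. For $v\ne0$ it says that the identity does not need the whole constraint $x+y+z=0$.

**Theorem B.** *Consider a nondegenerate solution on an abelian variety $A$ of dimension $g\ge1$.*

1. *We have $N\ge g+2$.*
2. *Suppose that $N=g+2$ and that every irreducible component of the divisors of the $c_i/c_j$ is ample, as is automatic when $A$ is simple. Then there are a smooth curve $C$ and an isogeny $A\to JC$ such that the solution is equivalent to the pull-back of (2).*

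*Conversely, (2) is nondegenerate.*

Finally we drop all periodicity assumptions. Let $\mathcal M$ be the field of meromorphic germs at $0\in\mathbb C^n$.

**Theorem C.** *Let $a,b,c\in\mathcal M^N$ solve (1).*

1. *There are a connected commutative algebraic group $G$, an analytic homomorphism $\varphi:\mathbb C^n\to G$ with Zariski dense image, and finitely many vectors $a^{(k)},b^{(l)},c^{(m)}\in\mathbb C(G)^N$, such that every triple $(a^{(k)},b^{(l)},c^{(m)})$ solves (1) on $G$ and*
$$a\in\sum_k\mathcal M\,\varphi^*a^{(k)},\qquad b\in\sum_l\mathcal M\,\varphi^*b^{(l)},\qquad c\in\sum_m\mathcal M\,\varphi^*c^{(m)}.$$
*Conversely, all such combinations solve (1).*
2. *Suppose that $N\ge3$, that no entry is zero, and that $a,b$ determine $c$ up to a factor. Then either the $c_i/c_j$ are pulled back from a group whose maximal abelian quotient has dimension less than $N-2$, or the solution is equivalent to the pull-back, by a linear map, of a nondegenerate solution on an abelian variety of dimension $N-2$.*

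Thus an $N$-term addition theorem as in C(2) has genus at most $N-2$. When the genus is maximal and the abelian variety is simple, the solution is a Baker–Akhiezer function. This extends the pattern of [BB] and [BK1] to all $N$.

We do not list the solutions with $N>g+2$, and we do not classify the case $N=g+2$ without ampleness. Further examples do occur there. If $\sum u_i=1$ and $\sum u'_j=1$ are two identities (2), each normalized by its last term, then $\sum u_i-\sum u'_j=0$ is extremal on the product of the two Jacobians.

**Method.** We read (1) as a statement about a sum of subvarieties in a semiabelian variety. In the extremal case we move one summand to the toric boundary, losing exactly one term at each step, until a three-term identity along a curve remains. This descent replaces general position. No trisecant criterion is used.

## 2. The lower bound

Tangent spaces in a commutative group are identified with subspaces of its Lie algebra. For abelian varieties the next lemma is well known; compare [De].

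**Lemma 1.** *Let $\mathbb G$ be a connected commutative algebraic group with Lie algebra $\mathfrak g$ and largest vector subgroup $U$. Let $W\subset\mathbb G$ be an irreducible subvariety with finite stabilizer.*

*(a) If $W=\overline{X+Y}$ with $X,Y$ irreducible, then for very general $w\in W$ each component of $X\cap(w-Y)$ lies in a coset of $U$. Hence $\dim W\ge\dim X+\dim Y-\dim U$. If $U=0$, equality holds.*

*(b) If $U=0$ and $W$ is a hypersurface, its Gauss map $W\dashrightarrow\mathbb P(\mathfrak g^*)$ is dominant.*

*Proof.* No nonzero vector of $\mathfrak g$ is everywhere tangent to $W$. Since $\ker\exp$ is countable, $T_wW\cap\ker\exp=0$ for very general $w$.

Suppose that $R$ is irreducible and $T_rR\subset T_wW$ for general $r\in R$. These tangent spaces span the Lie algebra of the algebraic subgroup generated by $R-R$. That subgroup is therefore simply connected, so it lies in $U$.

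For (a), take $R$ to be a component of $X\cap(w-Y)$. For $r\in R$ we have $R+(w-r)\subset W$, which gives the tangency. For (b), take $R$ to be a component through $w$ of a Gauss fibre. ∎

Fix a nondegenerate solution on $A$, normalized by $a_1=b_1=c_1=1$. Replace $(x,y)$ by $(x+\lambda,y-\lambda)$ in (1). By linear independence of characters, the terms in which $a_i$ and $b_i$ have the same multiplier form a vanishing subsum. It contains the first term, so it is the whole sum. The same argument applies to $c_i$. After an equivalence, the common multiplier $\chi_i$ of $a_i,b_i,c_i$ is unitary.

For $J\subset\{1,\dots,N\}$ with $|J|\ge2$, put

$$\mathbb P_J=\big(V\times\mathbb P(\mathbb C^J)\big)/\Lambda,\qquad \lambda\cdot(x,[t_j])=(x+\lambda,[\chi_j(\lambda)t_j]).$$

This is a projective bundle $\pi:\mathbb P_J\to A$. The divisors $\{t_j=0\}$ are numerically equivalent. Their complement $\mathbb G_J$ is a semiabelian variety, an extension of $A$ by the torus $T_J=(\mathbb C^*)^J/\mathbb C^*$. For $J'\subset J$ we regard $\mathbb P_{J'}$ as a coordinate subbundle of $\mathbb P_J$.

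Let $X_J,Y_J,Z_J\subset\mathbb G_J$ be the closures of the graphs of $[a_j]_{j\in J}$, $[b_j]_{j\in J}$ and $[c_j]_{j\in J}$. Each is birational to $A$. Let $\Sigma_J\subset \mathbb G_J$ be the irreducible hypersurface given, over general $s\in A$, by

$$\sum_{j\in J}t_jc_j(-s)=0.$$

The coordinates $z=-s$ and $u_j=t_jc_j(z)$ identify $\Sigma_J$ birationally with $A\times\Pi_J$, where $\Pi_J=\{\sum u_j=0\}\cong\mathbb P^{|J|-2}$. We omit $J$ when it is the whole index set. Equation (1) says that $X+Y\subset\Sigma$.

**Proof of Theorem B(1).** A one-parameter subgroup stabilizing $\overline{X+Y}$ would make the solution degenerate. So the stabilizer is finite, and Lemma 1 gives

$$2g=\dim\overline{X+Y}\le\dim\Sigma=g+N-2.\qquad∎$$

If $N=g+2$, then $\overline{X+Y}=\Sigma$. This gives the following property.

> **(I)** For general $s$, any $N-1$ of the functions $x\mapsto a_i(x)b_i(s-x)$ are linearly independent.

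In particular $a,b$ determine $c$ up to a factor. The same statements hold after permuting $a,b,c$.

**The solution (2).** For $x+y+z=0$, the products $\theta(x+e+p)\theta(y+p)\theta(z+p)$, with $p\in C$, are sections of a line bundle of degree $3g$ depending only on $e$. Choose $e$ so that this bundle is $\omega_C(\sum p_i)$. The residue theorem gives (2).

For general $s$, the products $\theta(x+e+p)\theta(s-x+p)$ are sections of a general line bundle $L$ of degree $2g$. By Jacobi inversion they span $H^0(L)$, which has dimension $g+1$. Also $H^0(L(-\sum p_i))=0$. So their values at the $p_i$ span a hyperplane, and $a,b$ determine $c$.

Degeneracy would now give $[e^{\nu_i\epsilon}c_i(z+\epsilon v)]=[c_i(z)]$. Comparing divisors shows that $v=0$, and then the $\nu_i$ are equal. Hence (2) is nondegenerate.

## 3. Descent to the boundary

In §§3–4 we assume the hypotheses of Theorem B(2).

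**Lemma 2.** *There are nonzero effective divisors $H_1,\dots,H_N$, pairwise without common components, such that $\operatorname{div}(c_i/c_j)=H_i-H_j$.*

*Proof.* Let $E$ be a prime divisor along which the orders of the $c_i$ are not all equal. It is ample by hypothesis. Divide (1) by a $c_i$ of least order and restrict to $z\in E$. Choose a minimal vanishing subsum of the surviving terms:

$$\sum_{j\in J}a_j(x)b_j(y)\bar c_j(z)=0\qquad(z\in E,\ x+y+z=0).$$

Here $2\le|J|\le N-1$. The graph of $[\bar c_j]$ is a subvariety $E'\subset\mathbb G_J$ of dimension $g-1$. The sum $X_J+E'$ lies in the hypersurface defined like $\Sigma_J$, with $b$ in place of $c$.

Suppose that $\overline{X_J+E'}$ has infinite stabilizer. Then for some nontrivial $(v,\nu)$,

$$\sum_{j\in J}e^{\nu_j\epsilon}a_j(x)b_j(y)\bar c_j(z)=0\qquad(z\in E,\ x+y+z=\epsilon v).$$

If $v=0$, this contradicts the minimality of $J$. If $v\ne0$, then $v$ is not everywhere tangent to the ample divisor $E$. So $s=\epsilon v-z$ fills an open set, contradicting (I).

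Lemma 1 now gives $2g-1\le g+|J|-2$, so $|J|=N-1$. Thus exactly one $c_i$ has more than the least order along $E$. Let $H_i$ collect these excess orders.

The $H_i$ are numerically equivalent. If they were zero, all $c_i$ would be constant, since the multipliers are unitary. The solution would then be degenerate. ∎

An element $(v,t)$ stabilizing $\Sigma_J$ has $v$ in the stabilizer of $H_j$ for $j\in J$, and $v$ determines $t$. So **every $\Sigma_J$ has finite stabilizer.**

Call an irreducible closed subvariety $D\subset\mathbb G_J$ **full** if $\overline{D+Y_J}=\Sigma_J$. For example, $X$ is full. By Lemma 1, a full $D$ has dimension $|J|-2$. Every point $(x,[t_j])$ of its closure $\overline D\subset\mathbb P_J$ satisfies

$$\sum_{j\in J}t_j\,b_j(y)\,c_j(-x-y)=0\quad\text{identically in }y.\tag{3}$$

The next lemma shows that $D$ has a boundary. Its proof sums points along fibres of a Gauss map, as in Abel's theorem. A related use of such sums appears in [GS, Lemma 7].

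**Lemma 3.** *If $|J|\ge3$, a full subvariety $D\subset\mathbb G_J$ is not complete.*

*Proof.* Suppose it is complete. Then $D$ lies in a coset of an abelian subvariety $S\subset\mathbb G_J$, and $\pi|_S$ has finite kernel. By Poincaré reducibility there is a homomorphism $\rho:\mathbb G_J\to S$ that factors through $\pi$ and restricts on $S$ to multiplication by a positive integer. Write $\mathfrak g=\operatorname{Lie}S\oplus\ker d\rho$, and write covectors accordingly as $\omega=(\xi,\eta)$.

Take general points $\mathbf x\in D$ and $\mathbf y\in Y_J$. Let $\mathbf z\in Z_J$ be the point over $-\pi(\mathbf x+\mathbf y)$, and let $\omega$ be conormal to $\Sigma_J$ at $\mathbf x+\mathbf y$. The hypersurface $\Sigma_J$ contains $D+\mathbf y$, $\mathbf x+Y_J$ and $(\mathbf x+\mathbf y+\mathbf z)-Z_J$. Hence $\omega$ is conormal to $D,Y_J,Z_J$ at $\mathbf x,\mathbf y,\mathbf z$ respectively. Also

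$$\rho\mathbf x+\rho\mathbf y+\rho\mathbf z=0.\tag{4}$$

By Lemma 1, the map $(\mathbf x,\mathbf y,\omega)\mapsto\omega\in\mathfrak g^*$ is dominant and generically finite. We may therefore regard $\mathbf x,\mathbf y,\mathbf z$ as points over an algebraic closure of $F=\mathbb C(\xi,\eta)$. A conormal variety has the dimension of its ambient group, so we obtain two facts.

- The point $\mathbf x$ is algebraic over $\mathbb C(\xi)$, because $(\mathbf x,\xi)$ lies in the conormal variety of $D$ in its $S$-coset.
- The field $F(\mathbf y)$ is the function field of the conormal variety of $Y_J$. In particular it is purely transcendental over $\mathbb C(y)\cong\mathbb C(A)$, where $y=\pi\mathbf y$.

Let $k$ be the algebraic closure of $\mathbb C(\xi)$ in $F(\mathbf y)$. Using the group law, define

$$\tau=\operatorname{Tr}_{F(\mathbf y)/k(\eta)}\mathbf y\in\mathbb G_J(k(\eta)).$$

*We claim that $\rho\tau$ is constant.* Write the pull-back by $\tau$ of the Maurer–Cartan form as $(\alpha,\beta)$, according to the splitting of $\mathfrak g$. These forms are closed. The conormal relation $\omega\cdot d\mathbf y=0$ holds for every conjugate of $\mathbf y$. Summing, and then differentiating, gives

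$$\xi\cdot\alpha+\eta\cdot\beta=0,\qquad d\xi\wedge\alpha+d\eta\wedge\beta=0.$$

An abelian variety contains no rational curves, so $\rho\tau\in S(k)$. Thus $\alpha$ involves only the $d\xi_i$. The mixed terms of the second equation then show that $\beta$ involves only the $d\eta_j$. The first equation now gives $\xi\cdot\alpha=0$.

On the other hand, $\rho\tau\in S(F(\mathbf y))=S(\mathbb C(y))$. So $\rho\tau=h(y)+\text{const}$ for a homomorphism $h:A\to S$. The relation $\xi\cdot\alpha=0$ becomes $\xi\circ dh=0$. The coordinates of $\xi$ are algebraically independent, so $h=0$. This proves the claim.

The fields $F(\mathbf y)$ and $\bar k=\overline{\mathbb C(\xi)}$ are linearly disjoint over $k$. Hence the conjugates summed in $\tau$ form a single orbit of $\operatorname{Gal}(\bar F/\bar k(\eta))$. So the sum of $\rho\mathbf y$ over this orbit is constant. The same argument applies to $\mathbf z$.

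This Galois group fixes $\mathbf x$. Summing (4) over a sufficiently large finite quotient of it shows that a positive multiple of $\rho\mathbf x$ is constant. But $\mathbf x$ is a generic point of $D$, we have $\dim D\ge1$, and $\rho$ is finite on $D$. This is a contradiction. ∎

**Proposition 4.** *Let $D\subset\mathbb G_J$ be full, with $|J|\ge3$. For every $k\in J$, the closure $\overline D$ contains a full subvariety of $\mathbb G_{J\setminus\{k\}}$.*

*Proof.* Choose a smooth projective model $M$ of $\overline D\times\overline Y_J$ on which both projections and the sum map $\mu:M\to A\times\Pi_J$ are morphisms. The map $\mu$ is surjective and generically finite. Let $B_j$ be the pull-back to $M$ of the divisor $\{t_j=0\}$ on $\overline D$.

*Step 1: some component of $B_k$ is not contracted.* For general $z\in A$, the fibre $M_z$ is irreducible and birational to $D$. By Bertini's theorem, the preimage in $M_z$ of a general line of $\Pi_J$ is an irreducible curve. Two general points of $M_z$ lie on such a curve.

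Suppose these curves miss $B_k$. By numerical equivalence they miss every $B_j$. The multipliers are unitary, so the functions $|t_i/t_j|$ are well defined, and by the maximum principle they are constant on each curve. They are then constant on $D$. This makes $D$ compact, contrary to Lemma 3.

So $B_k$ has a component $P$ such that $\mu(P)$ is a divisor dominating $A$.

*Step 2: leading terms along $P$.* A disc transverse to $P$ at a general point gives arcs $(x(\epsilon),[t_j(\epsilon)])$ in $\overline D$ and $(y(\epsilon),[t'_j(\epsilon)])$ in $\overline Y_J$. Write

$$t_j=\alpha_j\epsilon^{m_j}+\cdots,\qquad t'_j=\beta_j\epsilon^{n_j}+\cdots,$$

with $\alpha_j\beta_j\neq0$ and $\min m_j=\min n_j=0$. We have $m_k>0$. The point $z_0=-x(0)-y(0)$ is general in $A$, so $w_j=\alpha_j\beta_jc_j(z_0)$ is finite and nonzero.

Since $D+Y_J\subset\Sigma_J$, the identity

$$\sum_j t_j(\epsilon)\,t'_j(\epsilon')\,c_j\big(-x(\epsilon)-y(\epsilon')\big)=0$$

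holds for *independent* $\epsilon,\epsilon'$. If $(m,n)$ is minimal among the pairs $(m_j,n_j)$ in the componentwise order, the coefficient of $\epsilon^m\epsilon'^n$ gives

$$\sum_{j:\ (m_j,n_j)=(m,n)}w_j=0.\tag{5}$$

Let $I$ be the set of $j$ minimizing $m_j+n_j$. All pairs indexed by $I$ are minimal. The image of our point under $\mu$ has coordinates $u_j=w_j$ for $j\in I$, and $u_j=0$ otherwise. Because $\mu(P)$ is a divisor, there are two cases.

(i) $I=J\setminus\{l\}$ for some $l$. Then $\mu(P)=A\times\Pi_I$, so no proper subsum of $\sum_{j\in I}w_j$ vanishes. By (5), all pairs indexed by $I$ coincide, and $(m_l,n_l)$ is not minimal. Hence $m_j=0$ on $I$, and $l=k$.

(ii) $I=J$. The pairs take $r\ge2$ values, and (5) defines a linear subspace of codimension $r-1$ in $\Pi_J$. So $r=2$, and $\mu(P)$ is the product of $A$ with this subspace.

*Step 3: fullness.* Put $J'=\{j:m_j=0\}$. In both cases $|J'|\ge2$, the $n_j$ are constant on $J'$, and $(z_0,[w_j]_{j\in J'})$ is a general point of $A\times\Pi_{J'}$.

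As the point of $P$ varies, the points $(x(0),[\alpha_j]_{j\in J'})$ and $(y(0),[\beta_j]_{j\in J'})$ sweep out irreducible sets. Call their closures $D'\subset\overline D\cap\mathbb G_{J'}$ and $Y'\subset Y_{J'}$. We have just shown that $\overline{D'+Y'}=\Sigma_{J'}$. By (3), $D'+Y_{J'}\subset\Sigma_{J'}$. So $D'$ is full.

Applying Lemma 1 to both sums gives $\dim Y'=\dim Y_{J'}$. Therefore $y(0)$ is general in $A$, and all $n_j$ vanish. Since the $m_j$ are not all equal, this excludes case (ii). Hence $J'=J\setminus\{k\}$. ∎

## 4. Proof of Theorem B(2)

A condition in braces, such as $\{v-x\in H\}$, will denote the pulled-back divisor, with multiplicities.

### Two-term identities

Descend from $X$ to $J=\{j,k\}$. By (3) we obtain a point $x_{jk}=x_{kj}\in A$ such that

$$\frac{b_j}{b_k}(y)=\text{const}\cdot\frac{c_k}{c_j}(-x_{jk}-y).$$

So the divisors of the $b_j/b_k$ also have ample components. By Lemma 2 applied to $b$, they equal $E_j-E_k$, where the $E_j$ are effective and pairwise without common components. Thus

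$$E_j=\{y:\ -x_{jk}-y\in H_k\}\qquad(j\ne k).\tag{6}$$

It follows that all $E_i$ and $H_i$ are numerically equivalent and have the same finite stabilizer $\Delta$. Exchanging $a$ and $b$ gives the same conclusion for the divisors attached to $a$.

A multiplicative function with $\Delta$-invariant divisor is multiplicative for $A/\Delta$. We replace $A$ by $A/\Delta$, which preserves the hypotheses, and so assume $\Delta=0$. Then (6) determines $x_{jk}$ uniquely. Moreover $x_{12}\ne x_{13}$, because $H_2\ne H_3$.

### A three-term identity makes $A$ a Jacobian

This step is in the spirit of Gunning's argument [Gu], except that principality of the polarization is a conclusion.

Take a full curve $D\subset\mathbb G_{\{1,2,3\}}$. Let $C$ be the normalization of $\overline D$, with its map $\iota:C\to A$ and homogeneous coordinates $t_1,t_2,t_3$. By Proposition 4, $\iota(C)$ contains $x_{12},x_{13},x_{23}$, so $\iota$ is nonconstant. There is also a point $o\in C$ with $t_3(o)=0$, $t_1(o)t_2(o)\ne0$ and $\iota o=x_{12}$.

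Two points of $D$ over the same $x\in A$ would give two independent relations (3). Eliminating terms would give $x=x_{12}=x_{13}$, which is impossible. Hence $\iota$ is birational onto its image.

For $p,q\in C$ define

$$\Psi(p,y)=-\frac{t_1}{t_2}(p)\,\frac{b_1}{b_2}(y)\,\frac{c_1}{c_2}(-\iota p-y),$$

$$R(p,v)=\frac{t_2}{t_1}(p)\,\frac{c_1}{c_2}(\iota p-v),\qquad Q(p,q,v)=\frac{R(p,v)}{R(q,v)}.$$

The multipliers cancel, so $\Psi$ is rational on $C\times A$, each $R(\cdot,v)$ is rational on $C$, and $Q$ is rational on $C\times C\times A$. Direct substitution gives

$$Q(p,q,v)=\frac{\Psi(q,y)}{\Psi(p,y)},\qquad y=v-\iota p-\iota q.\tag{7}$$

Fix general $p,q$. Ample prime divisors have finite stabilizers, so they move when translated along $\iota(C)$. This rules out coincidences between the components of the divisors below.

By (3), $\Psi(o,\cdot)=1$, and $\Psi(p,\cdot)-1$ has zero divisor $E_3+\{-\iota p-y\in H_3\}$. By (7), $Q(p,q,\cdot)-1$ therefore vanishes on $\{v-\iota p-\iota q\in E_3\}$.

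Taking $q=o$ in (7) shows that $Q(p,o,\cdot)-1$ vanishes on $\{x_{12}-v\in H_3\}$. So does $Q(p,q,\cdot)-1$, since $Q(p,q,v)=Q(p,o,v)/Q(q,o,v)$. All these statements hold with multiplicities.

The polar divisor of $Q(p,q,\cdot)$ is numerically equivalent to $2H_1$, so we have found all the zeros of $Q(p,q,\cdot)-1$. On $C\times C\times A$, the zero divisor of $Q-1$ is thus

$$\{v-\iota p-\iota q\in E_3\}+\{x_{12}-v\in H_3\}+\mathcal E\times A$$

for an effective divisor $\mathcal E$ on $C\times C$.

At a general point $(p,q)$ of a component of $\mathcal E$, the functions $\frac{c_1}{c_2}(\iota p-v)$ and $\frac{c_1}{c_2}(\iota q-v)$ of $v$ are proportional. Since $\Delta=0$, this forces $\iota p=\iota q$. So $\mathcal E$ is supported on the diagonal. The diagonal occurs exactly once, because a general fibre of the nonconstant function $R(\cdot,v)$ is reduced.

Fix a general $v$ and put $L=\{x:v-x\in E_3\}$. For general $q$, the fibre of $R(\cdot,v)$ through $q$ is

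$$q+\iota^*\{x:\ x+\iota q\in L\}.$$

These fibres are linearly equivalent. If $\phi_L:A\to\operatorname{Pic}^0A$ denotes the polarization map, this says that

$$\iota^*\circ\phi_L\circ\iota_*=-\mathrm{id}\quad\text{on }JC.$$

Pull-back by the Abel–Jacobi map is $-\phi_{\Theta_C}^{-1}$ [BL, §11.3]. So $L$ pulls back under $\iota_*:JC\to A$ to the canonical principal polarization.

Consequently $\iota_*$ is injective and $(A,L)$ splits as a polarized product $JC\times A'$. By the Künneth formula, the divisor $L$ contains a translate of $\Theta_C\times A'$. Its components are ample, so $A'=0$.

Thus $A=JC$, and all $E_i$ and $H_i$ are translates of a symmetric theta divisor $\Theta$.

### All the points lie on one curve

After an equivalence, $c_i(z)=\theta(z+p_i)$ for distinct points $p_i\in A$. The ratios $b_i/b_j$ and $c_i/c_j$ have the same multiplier, so $E_i-E_j\sim H_i-H_j$. After a further equivalence, $b_i(y)=\theta(y+p_i)$. These changes only translate and rescale the coordinates in (3). Formula (6) now reads

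$$x_{jk}=p_j+p_k.$$

Hence the Abel–Jacobi curve $p_1+p_2+p_3-\iota(C)$ contains $p_1,p_2,p_3$. Rename this curve $C$. We claim that it contains every $p_i$. This is clear for $g=1$, so let $g\ge2$.

By Riemann–Roch, a line bundle $\mathcal L$ of degree one satisfies $\mathcal L+W_{g-2}\subset W_{g-1}$ if and only if it is effective. So a suitable translate $\Omega\subset A$ of the irreducible variety $W_{g-2}$ satisfies

$$p+\Omega\subset\Theta\iff p\in C.\tag{8}$$

Put $J_0=\{j:p_j\in C\}$, and suppose that $k\notin J_0$. Let $J=J_0\cup\{k\}$. Take a full $D\subset\mathbb G_J$ obtained from $X$ by descent. For $(x,[t_j])\in D$, equation (3) reads

$$\sum_{j\in J}t_j\,\theta(y+p_j)\,\theta(x+y-p_j)=0.$$

For $y\in\Omega$, all terms with $j\in J_0$ vanish. By (8), $\theta(y+p_k)$ does not vanish identically on $\Omega$. So $\theta(x+y-p_k)$ does, and (8) gives $x-p_k\in C$. Therefore

$$\pi(\overline D)\subset p_k+C.\tag{9}$$

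By Proposition 4, $\pi(\overline D)$ contains $x_{ij}$ for all distinct $i,j\in J$. Hence $q_{ij}=p_i+p_j-p_k$ lies on $C$.

For $l\in J_0\setminus\{1,2\}$, the degree two divisors $q_{12}+p_l$ and $q_{1l}+p_2$ on $C$ are linearly equivalent. They are distinct, because $p_2\ne p_l$ and $p_2\ne q_{12}$. So $C$ is hyperelliptic, and $p_l$ is the conjugate of $p_1+p_2-p_k$.

This holds for every $l\in J_0\setminus\{1,2\}$ and every $k\notin J_0$. The points $p_i$ are distinct, so there is only one such $l$ and one such $k$. Thus $N=4$, $J$ is the whole index set, and $D=X$. But then $\pi(\overline D)=A$, contradicting (9).

So all $p_i$ lie on $C$. Our solution has the same $b$ and $c$ as (2). By (I) it has the same $a$, up to a common factor. This proves Theorem B. ∎

## 5. Proof of Theorem A

Let $\{p_1,\dots,p_N\}\subset\Gamma$ be a minimal dependent subset. Riemann's formula

$$\theta(x+p)\theta(y+p)=K\Big(p+\frac{x+y}2\Big)\cdot K\Big(\frac{x-y}2\Big)$$

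turns the dependence into a solution of (1) with $a_i=b_i=\theta(\cdot+p_i)$. By minimality, the meromorphic vector $c$ is unique up to a factor and has no zero entry. Uniqueness implies that $c_i/c_j$ is multiplicative, with the same multiplier as $a_i/a_j$.

Suppose that this solution is degenerate. Uniqueness gives $[e^{\nu_i\epsilon}c_i(z+\epsilon v)]=[c_i(z)]$, where necessarily $v\ne0$. The divisors of the $c_i/c_j$ are then invariant under a nonzero abelian subvariety $B$. Their classes $\phi_\Theta(p_i-p_j)$ therefore restrict trivially to $B$. So all $p_i-p_j$ lie in $\phi_\Theta^{-1}(\operatorname{Pic}^0(A/B))$, which is a proper abelian subvariety. This contradicts the hypothesis.

Theorem B(1) now gives $N=g+2=|\Gamma|$. Since $\Theta$ is irreducible and ample, Theorem B(2) applies with $a$ and $c$ exchanged.

Comparing the divisors of the $a_i/a_j$ shows that $\Theta$ is the pull-back of a translate of $\Theta_C$. The isogeny therefore has degree one. The same comparison places the $p_i$ on a translate of $C$. ∎

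## 6. Proof of Theorem C

Part (1) is an analogue of Weierstrass's theorem on algebraic addition laws; see [Ab]. We use Weil's theorem [We] in the following form. Suppose that an irreducible variety has an associative rational composition law for which $(x,y)\mapsto(x,xy)$ and $(x,y)\mapsto(xy,y)$ are birational. Then the law is birationally that of an algebraic group.

For a subfield $L\subset\mathcal M$, write $L_x$ for its copy in the variable $x$, and $L_xL_y$ for the compositum.

**Lemma 5.** *Suppose that finitely many germs $f\in\mathcal M$ satisfy $f(x+y)\in\mathcal M_x\mathcal M_y$. Then they all lie in $\varphi^*\mathbb C(G)$ for some $G$ and $\varphi$ as in Theorem C.*

*Proof.* Add the germs $f(-x)$ to the list. Let $L$ be the field generated over $\mathbb C$ by these germs and all their derivatives. For each $f$, write

$$f(x+y)\sum_j\gamma_j(x)\delta_j(y)=\sum_i\alpha_i(x)\beta_i(y),$$

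with $\beta_i,\delta_j$ holomorphic, the $\delta_j$ linearly independent, and $\gamma_1=1$. Read this identity in $\mathcal M[[y]]$, where $f(x+y)\in L[[y]]$.

Applying an $L$-linear projection $\mathcal M\to L$ to the coefficients, we may assume that $\alpha_i,\gamma_j\in L$. Repeating the argument with $x$ and $y$ exchanged gives $f(x+y)\in L_xL_y$. By differentiation, the same holds for every element of $L$.

Let $L^0\subset L$ be generated by the finitely many $\alpha_i,\gamma_j$. Apply an $L^0$-linear projection $\mathcal M\to L^0$ to the identity above. Since $\mathcal M[[y]]$ is a domain, we get $f(x+y)\in L^0[[y]]$. So $L=L^0$ is finitely generated.

The map $f\mapsto f(x+y)$ now defines a commutative and associative rational law on a model of $L$. Since $L$ is stable under $x\mapsto-x$, we have $L_{x+y}L_y=L_xL_y$. Weil's theorem gives $L=\mathbb C(G)$.

The inclusion $L\subset\mathcal M$ is a meromorphic germ $\varphi$ with Zariski dense image in $G$, satisfying $\varphi(x+y)=\varphi(x)+\varphi(y)$. Its differential is constant, so it extends to an analytic homomorphism. ∎

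**Proof of C(1).** Given subsets $\mathcal A,\mathcal B\subset\mathcal M^N$, let $\mathcal C$ be the $\mathcal M$-space of all $c$ that solve (1) with every $a\in\mathcal A$ and $b\in\mathcal B$. We show that $\mathcal C$ has a basis whose entries satisfy the hypothesis of Lemma 5.

Let $\partial$ stand for the $n$ derivations $\partial_{x_r}-\partial_{y_r}$. In $(\mathcal M_x\mathcal M_y)^N$, consider the annihilator of all the vectors $\big(\partial^\alpha(a_i(x)b_i(y))\big)_i$. It is stable under $\partial$. The derivative of a vector in its reduced echelon basis has zero pivot coordinates, so it is zero. These basis vectors therefore depend only on $z=-x-y$, and they lie in $\mathcal C$. They span $\mathcal C$, since every element of $\mathcal C$ annihilates the same vectors.

Now define $\mathcal C$ from $\{a\},\{b\}$. In the same way define $\mathcal B$ from $\{a\},\mathcal C$, and then $\mathcal A$ from $\mathcal B,\mathcal C$. These spaces contain $c,b,a$ respectively, and every triple from them solves (1). Apply Lemma 5 to the entries of the three bases. The identities hold on $G$ by Zariski density. The converse follows from trilinearity. ∎

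**Proof of C(2).** Here $\mathcal C$ is a line, so we may take $c$ rational on $G$. Let $T=(\mathbb C^*)^N/\mathbb C^*$, and define $\Sigma\subset G\times T$ from $c$ as in §2. Let $X,Y\subset G\times T$ be the irreducible subvarieties whose general fibres over $G$ are given by the linear spans of the $a^{(k)}$ and of the $b^{(l)}$.

Then $X+Y\subset\Sigma$. A general fibre of $X+Y$ spans the corresponding hyperplane of $\Sigma$, since otherwise there would be a second vector $c$.

Let $S$ be the stabilizer of $\Sigma$. It meets $T$ trivially, so $\mathbb G=(G\times T)/S$ is an extension by $T$ of a quotient $G'$ of $G$. Put $m=\dim G'$. Let $g$ be the dimension of the maximal abelian quotient of $G'$, and let $U$ be the largest vector subgroup of $\mathbb G$. Then $g\le m-\dim U$.

The ratios $c_i/c_j$ are rational on $G/(S\cap G)$. This group is an extension of $G'$ by a subgroup of $T$, so its maximal abelian quotient also has dimension $g$.

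Let $X',Y'\subset\mathbb G$ be the fibrewise linear spans, over general points of $G'$, of the images of $X$ and $Y$. Their sum lies in $\Sigma/S$ and spans it fibrewise. Since $\Sigma/S$ has trivial stabilizer, so does $\overline{X'+Y'}$. Lemma 1 gives

$$2m-\dim U\le\dim X'+\dim Y'-\dim U\le\dim\overline{X'+Y'}\le m+N-2.$$

Hence $g\le N-2$.

Suppose that $g=N-2$. Then all these inequalities are equalities. By Lemma 1(a), the very general fibres of the sum map fill out cosets of $U$. So $U$ stabilizes $X'$, and hence $\overline{X'+Y'}$, which forces $U=0$.

Thus $G'=V/\Lambda$ is an abelian variety, and $X',Y'$ are rational sections over it. The extension $\mathbb G$ has the form $(V\times T)/\Lambda$ of §2. So $X'$, $Y'$ and $\Sigma/S$ define a solution on $G'$. It is nondegenerate, because $\overline{X'+Y'}=\Sigma/S$ has trivial stabilizer.

Finally, the homomorphism $\mathbb C^n\times T\to\mathbb G$ induced by $\varphi$ lifts to

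$$(x,[t_i])\mapsto\big(\ell(x),[e^{\ell_i(x)}t_i]\big)\in V\times T$$

with $\ell$ and the $\ell_i$ linear. This exhibits the original solution as equivalent to the pull-back by $\ell$ of the solution on $G'$. ∎

## References

[Ab] Y. Abe, *A statement of Weierstrass on meromorphic functions which admit an algebraic addition theorem*, J. Math. Soc. Japan 57 (2005).

[BB] H. W. Braden, V. M. Buchstaber, *The general analytic solution of a functional equation of addition type*, arXiv:funct-an/9508002.

[BC] M. Bruschi, F. Calogero, *General analytic solution of certain functional equations of addition type*, SIAM J. Math. Anal. 21 (1990).

[BK1] V. M. Buchstaber, I. M. Krichever, *Vector addition theorems and Baker–Akhiezer functions*, Teoret. Mat. Fiz. 94 (1993), 200–212.

[BK2] V. M. Buchstaber, I. M. Krichever, *Multidimensional vector addition theorems and the Riemann theta functions*, Int. Math. Res. Not. 1996, no. 10.

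[BL] C. Birkenhake, H. Lange, *Complex Abelian Varieties*, 2nd ed., Springer, 2004.

[De] O. Debarre, *Fulton–Hansen and Barth–Lefschetz theorems for subvarieties of abelian varieties*, J. reine angew. Math. 467 (1995).

[GL] M. G. Gulbrandsen, M. Lahoz, *Finite subschemes of abelian varieties and the Schottky problem*, arXiv:1004.1495.

[Gr] S. Grushevsky, *Cubic equations for the hyperelliptic locus*, Asian J. Math. 8 (2004), 161–172; corrected version, arXiv:math/0503026.

[GS] S. Grushevsky, A. Shatsila, *The $\Gamma_{00}$ conjecture and hyperelliptic Jacobians*, arXiv:2612.06158.

[Gu] R. C. Gunning, *Some curves in abelian varieties*, Invent. Math. 66 (1982).

[PP] G. Pareschi, M. Popa, *Castelnuovo theory and the geometric Schottky problem*, arXiv:math/0407370.

[We] A. Weil, *On algebraic groups of transformations*, Amer. J. Math. 77 (1955).
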